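\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Identity Testing in Unknown Variable Order\\ via Scaling and Shifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

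\begin{document}
\maketitle

\begin{abstract}
We construct explicit hitting sets of size $d^2\cdot n^{O(\log w)}$ for read-once oblivious algebraic branching programs with $n$ variables, individual degree $d$, width $w$, and \emph{unknown} variable order, over fields of characteristic zero or greater than $d$. This matches the exponent that Gurjar, Korwar and Saxena obtained for known order. For unknown order, the bound of Guo and Gurjar has exponent $\Omega(\log n/\log\log n)$ at every width. Over arbitrary fields we obtain size $n^{O(\log(wd))}$.

Our generator alternates scalings of the variables with shifts. The analysis keeps the coefficient space of each block of variables $t$-adically close to the span of a few monomials in a few variables, so that joining two blocks costs a factor $\mathrm{poly}(w)$ rather than $\mathrm{poly}(n)$. An expander walk supplies the hash functions that tell those variables apart.

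The argument does not need the blocks to lie along a path. It gives the same bounds for tree tensor networks whose tree is unknown, and it gives exponent $O(\log w)$ for sums of a constant number of programs in different orders.
\end{abstract}

\section{Overview}\label{s.intro}

Polynomial identity testing (PIT) asks whether a succinctly described polynomial is zero. A random evaluation settles the question with high probability, and the challenge is to do without the randomness. When the tester may only evaluate the polynomial, a deterministic test for a class $\mathcal C$ amounts to a \emph{hitting set}: a set of points such that every nonzero member of $\mathcal C$ is nonzero at one of them.

A central test case is the class of \emph{read-once oblivious algebraic branching programs} (ROABPs). An ROABP of width $w$ and individual degree $d$ computes
\[
 f=M_1(x_{\pi(1)})\,M_2(x_{\pi(2)})\cdots M_n(x_{\pi(n)}),
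\]
where $\pi$ is a permutation of $[n]$, the \emph{variable order}. The $M_i$ are matrices with at most $w$ rows and columns whose entries are univariate polynomials of degree at most $d$. The first matrix is a row and the last is a column.

If the program is given, PIT takes polynomial time~\cite{RS05}. The size of the available hitting sets depends on whether $\pi$ is known. For known order, Forbes and Shpilka~\cite{FS13} achieved size $(ndw)^{O(\log n)}$. Gurjar, Korwar and Saxena~\cite{GKS17} lowered this to $d\cdot n^{O(\log w)}$ when the characteristic is zero or sufficiently large. For unknown order, Agrawal, Gurjar, Korwar and Saxena~\cite{AGKS15}, improving on~\cite{FSS14}, reached $(ndw)^{O(\log n)}$. In zero or large characteristic, Guo and Gurjar~\cite{GG20} then obtained size polynomial in
\begin{equation}\label{eq.GG}
 d\cdot(nw)^{\log n/\max(1,\ \log\log n-\log\log w)} .
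\end{equation}
This is still the bound quoted in recent work~\cite{KST26}. Its exponent is at least $\log n/\log\log n$ however small $w$ is.

Hu, van Melkebeek and Morgan~\cite{HvMM24} approached unknown order through the vanishing ideal of the Shpilka--Volkovich generator~\cite{SV15}. They showed that the generator with parameter $l$ hits ROABPs of width less than $l/3+1$, provided that the polynomial has a monomial of degree at most $l+1$. They pointed to polynomial-size hitting sets for constant width as the goal behind removing that proviso.

\paragraph{Main result.}
We show that the known-order exponent is attainable in unknown order, at every width. A hitting set is \emph{explicit} if it can be listed deterministically with a number of bit operations and field operations polynomial in the stated size bound. As usual, a finite field that is too small is replaced by an extension. Throughout, $n,w,r\ge2$ and $d\ge1$. We call the characteristic \emph{good} if it is zero or greater than $d$.

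\begin{theorem}[ROABP hitting sets]\label{thm.roabp}
ROABPs with $n$ variables, width $w$, individual degree $d$, and unknown variable order have an explicit hitting set of size $d^2\cdot n^{O(\log w)}$ in good characteristic, and of size $n^{O(\log(wd))}$ over every field.
\end{theorem}

For $w=2^{(\log n)^\alpha}$ with $0<\alpha<1$, the exponent of $n$ drops from $\Theta(\log n/\log\log n)$ in~\eqref{eq.GG} to $O((\log n)^\alpha)$. For polylogarithmic width it drops to $O(\log\log n)$. For constant width the hitting set has polynomial size, which reaches the goal set in~\cite{HvMM24}, though with a different generator. For multilinear programs the bound $n^{O(\log w)}$ holds in every characteristic, whereas~\cite{GKS17} restricts the characteristic even for known order.

\paragraph{Hierarchies.}
The proof uses only one property of ROABPs: the variables can be split recursively into sets that interact weakly with the rest.

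\begin{definition}[coefficient space, hierarchy]\label{def.hier}
For $I\subseteq[n]$ and a polynomial $f$, view $f$ as a polynomial in the variables outside $I$, with coefficients in $\F[x_I]$. The $\F$-span of these coefficients is the \emph{coefficient space} $V_I(f)$. For a space $V$ of polynomials, put $V_I(V)=\sum_{f\in V}V_I(f)$.

A \emph{hierarchy} on a set of variables is a rooted tree whose nodes are subsets. The root is the whole set, the leaves are the singletons, and every other node is the disjoint union of its two children. A polynomial or space \emph{has rank at most $r$} on a hierarchy if its coefficient space at every node has dimension at most $r$.
\end{definition}

\begin{theorem}[hierarchy hitting sets]\label{thm.hier}
Consider the $n$-variate polynomials of individual degree at most $d$ that have rank at most $r$ on some hierarchy of depth at most $\Delta$. They have an explicit hitting set of size $d^2\cdot r^{O(\Delta)}$ in good characteristic, and of size $(rd)^{O(\Delta)}$ over every field.
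\end{theorem}

Theorem~\ref{thm.roabp} is the case $r=w^2$ and $\Delta=\lceil\log_2 n\rceil$.

\paragraph{Applications.}
Say that $f$ has \emph{bond dimension} at most $w$ if the variables can be placed at the leaves of a tree of maximum degree $3$ such that $\dim V_I(f)\le w$ whenever $I$ is the set of variables on one side of an edge. This is the class of tree tensor networks. The tree need not be balanced. Read-once formulas have bond dimension at most $2$, so the next result also extends the polynomial-size hitting sets of Minahan and Volkovich~\cite{MV18} for them.

\begin{corollary}[unknown trees]\label{cor.tree}
The bounds of Theorem~\ref{thm.roabp} hold for the polynomials of individual degree at most $d$ and bond dimension at most $w$, without knowledge of the tree.
\end{corollary}

For sums of $c$ ROABPs in different orders, Gurjar, Korwar, Saxena and Thierauf~\cite{GKST17} gave hitting sets of size $(ndw)^{2^{O(c)}\log(ndw)}$. We remove $n$ and $d$ from the exponent.

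\begin{theorem}[sums]\label{thm.sums}
In good characteristic there is an explicit hitting set of size $(nd)^{O(2^c\log(cw))}$ for sums of $c$ polynomials of individual degree at most $d$, each of which has ROABP width or bond dimension at most $w$. Each summand may use its own order or tree.
\end{theorem}

\paragraph{Techniques.}
A seed selects a curve of the form
\begin{equation}\label{eq.shape}
 G_i(t)=t^{c_{i,1}}\Bigl(1+t^{c_{i,2}}\bigl(1+\cdots t^{c_{i,k-1}}(1+t^{c_{i,k}})\cdots\bigr)\Bigr),\qquad i\in[n],
\end{equation}
with $k=O(\Delta)$. The curve arises from $k$ substitutions $y_i\gets t^{\omega_i}(1+y_i)$, each a scaling followed by a shift. We group the substitutions into rounds of two.

The usual level-by-level argument pays a factor $\mathrm{poly}(n)$ per level, for two reasons. The weights of one level must dominate the total weight of all later levels, which is a sum over up to $n$ variables. And the weights must be good for all blocks of the level at once. We avoid both costs with three ideas.

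\begin{itemize}
\item \emph{A local invariant.} We treat each coefficient space as a space over $\F((t))$. We maintain that, up to a relative error $t^\gamma$, it lies in the span of at most $r$ monomials, and that this span is invariant under shifts. Such monomials involve at most $r$ variables and have low degree. A later scaling therefore reduces $\gamma$ only in proportion to its weights on those few variables. The invariant passes to products and subspaces with no loss in $\gamma$.

\item \emph{Merging at cost $\mathrm{poly}(r)$.} If the invariant holds for two siblings, their parent is close to the span of $r^2$ monomials. The first scaling of a round isolates at most $r$ of them. After the shift, the second scaling replaces these by a shift-invariant set of the same size. This is the Merge Lemma (Lemma~\ref{lem.merge}). It succeeds with constant probability, and a failure merely postpones the merge.

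\item \emph{Hashing along an expander walk.} A merge needs a hash function that separates the at most $2r$ variables involved. A fresh function in each round would be too expensive. Reusing randomness is delicate, because the variables involved depend on the earlier rounds. However, $k$ rounds before a merge they are confined to a set of size $2^{k+1}r$, while an expander walk mixes at rate $16^{-k}$. A potential function turns this comparison into a proof that a constant number of new bits per round suffices for the hash functions.
\end{itemize}

Several ingredients have precedents. Isolating a basis by weights is due to~\cite{AGKS15}, in the tradition of~\cite{MVV87}, and concentrating coefficients by shifts goes back to~\cite{ASS13}. Forbes, Ghosh and Saxena~\cite{FGS18} (see also~\cite{AFGS17}) showed that shifting by a basis-isolating weight assignment yields a cone-closed basis; our Lemma~\ref{lem.closure} is a variant of their theorem. The weights $a^{h(i)}\bmod p$ follow Klivans and Spielman~\cite{KS01}, and the hash family is that of Carter and Wegman~\cite{CW79}. Recycling randomness with expanders is classical~\cite{AKS87,INW94}. Section~\ref{s.sums} adapts the strategy of~\cite{GKST17}. Tree-shaped analogues of ROABPs were studied by Saptharishi and Tengse~\cite{ST17}. What we add is the approximate invariant, the resulting local cost of a merge, and the analysis of the walk against adaptively chosen variables.

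\paragraph{Related recent work and further research.}
Polynomial-size hitting sets were recently found for polynomials with few partial derivatives and for noncommutative formulas and branching programs~\cite{BLMSSS26,OpenAI26}. Those results do not cover ROABPs, which can have exponentially many independent derivatives and must be evaluated at commuting values. The preprint~\cite{SS26} announces a test for unknown order in time $n\cdot(wd)^{O(w^2)}$. We have not verified it and do not use it; that bound exceeds ours once $w$ is much larger than $\sqrt{\log n}$.

Our results stop short in three places. For $w=n^{\Omega(1)}$ the size remains quasi-polynomial, and polynomial size in that regime is the main open problem. In small characteristic we pay a factor $n^{O(\log d)}$, because a shift-invariant space such as $\spn(1,y^{p^j})$ can have high degree. Finally, we do not determine whether the Shpilka--Volkovich generator itself achieves the exponent $O(\log w)$.

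\paragraph{Organization.}
Section~\ref{s.hier} builds hierarchies for ROABPs and trees. Section~\ref{s.gen} defines the generator, states its concentration property, and derives Theorems~\ref{thm.roabp} and~\ref{thm.hier} and Corollary~\ref{cor.tree} from that property. Section~\ref{s.merge} proves the Merge Lemma, and Section~\ref{s.walk} uses it to establish concentration. Section~\ref{s.sums} treats sums.

\section{Hierarchies}\label{s.hier}

For spaces $V$ and $V'$ of polynomials, $V\cdot V'$ denotes the span of all products. The dimension of $V_I(f)$ is the rank of the coefficient matrix of $f$ with respect to $I$ and its complement $\bar I$. In particular, $\dim V_I(f)=\dim V_{\bar I}(f)$.

\begin{proposition}\label{prop.tensor}
If $I$ and $J$ are disjoint, then $V_{I\cup J}(V)\subseteq V_I(V)\cdot V_J(V)$ for every space $V$.
\end{proposition}
\begin{proof}
Let $g\in V_{I\cup J}(V)$. Its coefficients as a polynomial in $x_J$ lie in $V_I(V)$, and its coefficients as a polynomial in $x_I$ lie in $V_J(V)$. So $g$ belongs to $(V_I(V)\otimes\F[x_J])\cap(\F[x_I]\otimes V_J(V))$, which equals $V_I(V)\otimes V_J(V)$.
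\end{proof}

\begin{proposition}\label{prop.hier}
A polynomial with an ROABP of width $w$ has rank at most $w^2$ on a hierarchy of depth $\lceil\log_2n\rceil$. A polynomial of bond dimension at most $w$ has rank at most $w^3$ on a hierarchy of depth $O(\log n)$.
\end{proposition}
\begin{proof}
For an ROABP, halve the variable order repeatedly. The coefficient space of an interval is contained in the span of the entries of the product of its matrices, and there are at most $w^2$ entries.

For a tree we use a standard balancing argument. Let $C$ be a connected set of vertices with $b$ outgoing edges, and let $I$ be the set of variables in $C$. Then $\bar I$ is a disjoint union of $b$ sets, each being one side of an edge. By Proposition~\ref{prop.tensor}, $\dim V_I(f)=\dim V_{\bar I}(f)\le w^b$. It therefore suffices to split the tree recursively into connected sets with $b\le3$.

Suppose that $b\le2$ and $|C|\ge2$. As the maximum degree is $3$, some edge splits $C$ into two parts with at most $(2|C|+1)/3\le5|C|/6$ vertices each. Both parts have at most $3$ outgoing edges.

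Suppose that $b=3$. The paths between the three outgoing edges meet at a vertex $v\in C$, and each component of $C-v$ is incident with exactly one of these edges. Split off the components one at a time. Each has $2$ outgoing edges, and the remainder keeps $3$ until it is the single vertex $v$.

Thus the size shrinks by a constant factor every four levels. Discarding the parts without variables and suppressing nodes with one child yields the hierarchy.
\end{proof}

\section{Generator}\label{s.gen}

Let $\K=\F((t))$. For a finite set $E\subseteq\N^n$, write $\F[E]$ and $\K[E]$ for the spans of the monomials $y^e$ with $e\in E$. A variable $i$ \emph{occurs} in $E$ if $e_i>0$ for some $e\in E$. All exponent vectors below have entries at most $d$.

\begin{definition}[closed set]
A nonempty finite set $E\subseteq\N^n$ is \emph{closed} if $\alpha\in E$ whenever $e\in E$, $\alpha\le e$, and $\binom e\alpha=\prod_i\binom{e_i}{\alpha_i}$ is nonzero in $\F$.
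\end{definition}

If $E$ is closed, then $0\in E$, and $\F[E]$ is invariant under $y\gets1+y$ by the binomial theorem. If $E_1$ and $E_2$ are closed and no variable occurs in both, then $E_1+E_2$ is closed. Put
\[
 D=\begin{cases}2r&\text{in good characteristic,}\\ 2dr&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{prop.closed}
Let $E$ be closed with $|E|\le r$. Then at most $r$ variables occur in $E$. Every $e\in E$ has at most $\log_2r$ nonzero entries and total degree at most $D/2$.
\end{proposition}
\begin{proof}
Replacing any entries of $e\in E$ by zero gives a member of $E$, since the binomial coefficient is $1$. This proves the bounds on the number of variables and of nonzero entries, and it bounds the degree by $dr$. In good characteristic every $\alpha\le e$ belongs to $E$. A chain from $0$ to $e$ then shows that the degree is less than $r$.
\end{proof}

\paragraph{Parameters.}
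The generator depends on $n,d,r$ and a number of rounds $L$. Let $m=2^{17}r^4$. Let $p$ be the least prime greater than $\max(2r^4m,D)$, and let $q$ be the least prime greater than $\max(n,m)$. Set
\[
 A=pD,\qquad B=8rA^2+1,\qquad \gamma_j=B^{2(L-j)},\qquad \mu_j=B\gamma_{j+1}.
\]

For $z=(\alpha,\beta)\in\Z_q^2$, let $h_z(i)=((\alpha i+\beta)\bmod q)\bmod m$. For distinct $i,i'\in[n]$ and uniform $z$, the pair $(\alpha i+\beta,\alpha i'+\beta)$ is uniform in $\Z_q^2$. Hence
\begin{equation}\label{eq.collide}
 \Pr_z[h_z(i)=h_z(i')]\le\frac1m+\frac1q\le\frac2m=\Bigl(\frac1{256\,r^2}\Bigr)^2 .
\end{equation}

We use the following result of Gabber and Galil~\cite{GG81}, in the form of~\cite[Theorem~8.2]{HLW06}: for every $q$ there is an explicit $8$-regular undirected graph on $\Z_q^2$ all of whose eigenvalues but the first have absolute value at most $5\sqrt2$. Let $\Gamma$ be its $23$rd power. Then $\Gamma$ has constant degree. Since $(5\sqrt2/8)^{23}<1/16$, its averaging operator $M$ shrinks the $\ell_2$-norm of every function of mean zero by a factor of at least $16$.

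\begin{definition}[generator]\label{def.gen}
A \emph{seed} consists of a walk $z_0,\dots,z_{L-1}$ in $\Gamma$ together with $a_j\in\Z_p$ and $\sigma_j\in[4rA]$ for $0\le j<L$. Let $s_j=2\mu_j\sigma_j$. Let $u_{j,i}$ be the element of $\{1,\dots,p\}$ that is congruent to $a_j^{h_{z_j}(i)}$ modulo $p$, where $0^0=1$.

Start with the substitution
\begin{equation}\label{eq.init}
 x_i\gets t^{(d+1)\gamma_0}\bigl(1+t^{\gamma_0}(1+y_i)\bigr).
\end{equation}
Then, for $j=0,\dots,L-1$ in turn, perform \emph{round $j$}:
\begin{equation}\label{eq.round}
 y_i\gets t^{s_ju_{j,i}}\bigl(1+t^{\gamma_{j+1}u_{j,i}}(1+y_i)\bigr).
\end{equation}
The composite has the form $x_i\gets G_i(t)+t^{b_i}y_i$ with $b_i=\deg G_i$. The \emph{curve} of the seed is $G=(G_1,\dots,G_n)$.
\end{definition}

The parameters are chosen so that
\begin{equation}\label{eq.budget}
 s_jA+\mu_j\le\gamma_j\qquad\text{and}\qquad\gamma_{j+1}(A+1)\le\mu_j .
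\end{equation}
In particular, round $j$ adds at most $\gamma_j$ to the degree, and $\deg G_i\le(d+4)\gamma_0$. As $m$, $p$, $A$ and $B$ are all $D^{O(1)}$,
\begin{equation}\label{eq.size}
 \text{there are at most } n^2\cdot D^{O(L)}\text{ seeds,}\qquad\text{and}\qquad \deg G_i\le d\cdot D^{O(L)} .
\end{equation}

The main technical statement is the following.

\begin{theorem}[concentration]\label{thm.conc}
Let $V$ be a nonzero space of polynomials of individual degree at most $d$ in a nonempty subset of the variables. Suppose that $V$ has rank at most $r$ on a hierarchy of depth at most $\Delta$ on that subset, and let $L\ge7\Delta+3\ell+3$. Then for all but a $2^{-\ell}$ fraction of the seeds there is a closed set $E$ with $|E|=\dim V$ and the following property: for every nonzero $f$ in the $\K$-span of $V$, the polynomial $f(G(t)+y)$ contains a monomial $y^e$ with $e\in E$.
\end{theorem}

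We prove Theorem~\ref{thm.conc} in the next two sections. The hitting sets follow from it directly.

\begin{proof}[Proof of Theorem~\ref{thm.hier}, Theorem~\ref{thm.roabp} and Corollary~\ref{cor.tree}]
Take $L=7\Delta+6$ and $V=\spn(f)$ for a nonzero $f$ in the class. The only closed set of size one is $\{0\}$. So for at least half of the seeds, $f(G(t))$ is a nonzero polynomial in $t$. Its degree is at most $nd(d+4)\gamma_0$. Evaluating every curve at one more than this many field elements yields a hitting set. By~\eqref{eq.size} and $n\le2^\Delta$, its size is $d^2\cdot D^{O(\Delta)}$. This proves Theorem~\ref{thm.hier}. The other two statements follow by Proposition~\ref{prop.hier}, since $w^{O(\log n)}=n^{O(\log w)}$.
\end{proof}

\section{Merge Lemma}\label{s.merge}

For $g\in\K[y]$, let $\ord g$ be the least $t$-adic order of a coefficient of $g$, with $\ord0=\infty$. We write $O(t^\gamma)$ for a polynomial of order at least $\gamma$. All spaces in this section are finite-dimensional.

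\begin{definition}[closeness]\label{def.close}
Let $W\subseteq\K[y]$ be a $\K$-space, $U\subseteq\F[y]$ an $\F$-space, and $\gamma\ge1$. We say that $W$ is \emph{$\gamma$-close} to $U$ if every $g\in W$ can be written as $g=g_1+g_2$ with $g_1$ in the $\K$-span of $U$ and $\ord g_2\ge\ord g+\gamma$. When $U=\F[E]$, we say that $W$ is $\gamma$-close to $E$.
\end{definition}

In such a decomposition, $\ord g_1=\ord g$. When $U=\F[E]$ we may take $g_1$ to be the projection of $g$ onto $\K[E]$, and this projection is injective on $W$. Closeness passes to subspaces of $W$.

\begin{lemma}[Merge Lemma]\label{lem.merge}
Let $W_1$ and $W_2$ be $\K$-spaces of polynomials in disjoint sets of variables. Suppose that they are $\gamma_j$-close to closed sets $E_1$ and $E_2$ of size at most $r$ in their respective variables. Let $W\subseteq W_1\cdot W_2$ be a nonzero space of dimension at most $r$. Denote the image of a space under round $j$ by a superscript $+$.
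\begin{enumerate}
\item For every choice of $z_j,a_j,\sigma_j$, the space $W_1^+$ is $\gamma_{j+1}$-close to $E_1$.
\item Suppose that $h_{z_j}$ is injective on the variables occurring in $E_1+E_2$. Then with probability at least $1/2$ over $a_j$ and $\sigma_j$, the space $W^+$ is $\gamma_{j+1}$-close to a closed subset of $E_1+E_2$ of size $\dim W$.
\end{enumerate}
\end{lemma}

\begin{example}
Let $W=\spn(1,y_1y_2)$, which is spanned by monomials that do not form a closed set. The shift $y\gets1+y$ turns it into $\spn(1,\ y_1+y_2+y_1y_2)$. A scaling that gives $y_1$ a smaller positive weight than $y_2$ makes this space close to $\spn(1,y_1)$. The monomials now form a closed set, and $y_2$ survives only in the error terms.
\end{example}

\paragraph{Ingredients.}
For $\omega\in\N^n$, let $\Sc_\omega$ denote the scaling $y_i\gets t^{\omega_i}y_i$, and let $\Sh$ denote the shift $y_i\gets1+y_i$. A scaling never lowers the order. If $\ip\omega e\le a$ for all $e\in E$, then it raises the order of an element of $\K[E]$ by at most $a$. So if $g=g_1+g_2$ is as in Definition~\ref{def.close} and $g_1\in\K[E]$, then
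\begin{equation}\label{eq.loss}
 \ord\Sc_\omega g_2\ \ge\ \ord\Sc_\omega g_1+\gamma-a .
\end{equation}

The first ingredient records how closeness behaves under our operations.

\begin{proposition}\label{prop.basic}\leavevmode
\begin{enumerate}
\item If $W$ is $\gamma$-close to $U$, then $\Sh W$ is $\gamma$-close to $\Sh U$. In particular, shifting preserves $\gamma$-closeness to a closed set.
\item If $W$ is $\gamma$-close to $E$ and $\ip\omega e\le a<\gamma$ for all $e\in E$, then $\Sc_\omega W$ is $(\gamma-a)$-close to $E$.
\item If $W_1$ and $W_2$ are in disjoint variables and are $\gamma$-close to $E_1$ and $E_2$, then $W_1\cdot W_2$ is $\gamma$-close to $E_1+E_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
The shift and its inverse have coefficients in $\F$, so the shift preserves orders. This gives part~1. Part~2 follows from~\eqref{eq.loss}.

For part~3, the elements of $W_1$ of nonnegative order form a free $\F[[t]]$-module. A basis $(g_a)$ of this module is a $\K$-basis of $W_1$. Its reductions modulo $t$ are linearly independent over $\F$, since otherwise a combination with a unit coefficient could be divided by $t$ inside the module. Choose a basis $(g'_b)$ of $W_2$ in the same way. As the variables are disjoint, the products $g_ag'_b$ also have independent reductions. Therefore
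\[
 \ord\sum_{a,b}\lambda_{ab}\,g_ag'_b=\min_{a,b}\ord\lambda_{ab}\qquad\text{for all }\lambda_{ab}\in\K .
\]
Each product is an element of $\K[E_1+E_2]$ plus $O(t^\gamma)$, and the claim follows.
\end{proof}

Say that $u\in\N^n$ \emph{separates} $E$ if the weights $\ip ue$ for $e\in E$ are distinct. The second ingredient isolates a basis with a prescribed margin. Because the coefficients lie in $\K$, their orders act as arbitrary offsets, and separation alone does not prevent ties. We therefore vary the scale of the weights.

\begin{lemma}[isolation with a margin]\label{lem.isolate}
Let $W$ have dimension $k\ge1$ and be $\gamma$-close to $E$. Let $u$ separate $E$, with weights at most $a$. Then there is a set of at most $ka$ real numbers with the following property. Suppose that the integers $s\ge0$ and $\mu\ge1$ satisfy $sa+\mu\le\gamma$, and that $s$ is at distance at least $\mu$ from the set. Then $\Sc_{su}W$ is $\mu$-close to a subset of $E$ of size $k$.
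\end{lemma}
\begin{proof}
Let $\overline W$ be the projection of $W$ onto $\K[E]$, which has dimension $k$. Write a basis of $\overline W$ as the rows of a $k\times|E|$ matrix. For a $k$-subset $S\subseteq E$, let $\nu_S$ be the order of the minor with columns $S$. After the scaling $\Sc_{su}$, this minor has order
\[
 \lambda_S(s)=\nu_S+s\sum_{e\in S}\ip ue .
\]
The function $\lambda=\min_S\lambda_S$ of a real variable is concave and piecewise linear, with integer slopes between $0$ and $ka$. It thus has at most $ka$ breakpoints, and these form our set.

Let $s$ be at distance at least $\mu$ from all breakpoints, and let $S$ attain the minimum at $s$. Then $\lambda=\lambda_S$ on $[s-\mu,s+\mu]$. Let $S'$ arise from $S$ by exchanging one element, and suppose that its minor is nonzero. Since $u$ separates $E$, the linear function $\lambda_{S'}-\lambda_S$ has a nonzero integer slope. It is nonnegative on $[s-\mu,s+\mu]$, so its value at $s$ is at least $\mu$.

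The space $\Sc_{su}\overline W$ has a basis of the form $y^e+\sum_{e'\in E\setminus S}c_{e,e'}y^{e'}$ for $e\in S$. By Cramer's rule, $c_{e,e'}$ is, up to sign, the minor of $(S\setminus\{e\})\cup\{e'\}$ divided by the minor of $S$. So $\ord c_{e,e'}\ge\mu$, and $\Sc_{su}\overline W$ is $\mu$-close to $S$. By~\eqref{eq.loss}, each element of $\Sc_{su}W$ differs from its projection by a relative error of order at least $\gamma-sa\ge\mu$. Hence $\Sc_{su}W$ is $\mu$-close to $S$ as well.
\end{proof}

The third ingredient handles spaces that are close to a space defined over $\F$. There are no offsets in this case, and no randomness is needed. If $U\subseteq\F[E]$ and $u$ separates $E$, every nonzero element of $U$ has a unique monomial of least weight. Let $\In_u(U)\subseteq E$ be the set of the exponents of these monomials. By Gaussian elimination, $|\In_u(U)|=\dim U$.

\begin{lemma}[leading monomials]\label{lem.lead}
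Let $U\subseteq\F[E]$, and let $u$ separate $E$, with weights at most $a$. If $W$ is $\mu$-close to $U$ and the integer $s\ge1$ satisfies $s(a+1)\le\mu$, then $\Sc_{su}W$ is $s$-close to $\In_u(U)$.
\end{lemma}
\begin{proof}
The space $U$ has a basis $(g_e)_{e\in\In_u(U)}$ in which $g_e$ is $y^e$ plus monomials of greater weight. Then $\Sc_{su}g_e=t^{s\ip ue}(y^e+O(t^s))$. So the $\K$-span of $\Sc_{su}U$ is $s$-close to $\In_u(U)$. By~\eqref{eq.loss}, each element of $\Sc_{su}W$ differs from an element of that span by a relative error of order at least $\mu-sa\ge s$.
\end{proof}

The last ingredient restores closedness.

\begin{lemma}[closure]\label{lem.closure}
Let $E$ be closed, let $S\subseteq E$ be nonempty, and let $U=\Sh\F[S]\subseteq\F[E]$. If $u$ has positive entries and separates $E$, then $\In_u(U)$ is a closed subset of $E$ of size $|S|$.
\end{lemma}
\begin{proof}
The space $U$ is spanned by the polynomials $(1+y)^e$ with $e\in S$. For new variables $v_1,\dots,v_n$, the substitution $y_i\gets y_i+v_i+y_iv_i$ maps $(1+y)^e$ to $(1+v)^e(1+y)^e$. It therefore maps every $g\in U$ to a polynomial $\sum_\beta v^\beta g_\beta(y)$ with all $g_\beta\in U$.

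Let $y^e$ be the lightest monomial of $g$, scaled to have coefficient $1$. Give $v_i$ the weight $u_i$. As $u_i>0$, the term $y_iv_i$ is heavier than $y_i$ and $v_i$. So the part of least weight in the image of $g$ is
\[
 (y+v)^e=\sum_{\alpha\le e}\binom e\alpha\,y^\alpha v^{e-\alpha}.
\]
Whenever $\binom e\alpha\ne0$ in $\F$, the polynomial $g_{e-\alpha}\in U$ thus has lightest monomial $y^\alpha$. Hence $\alpha\in\In_u(U)$.
\end{proof}

\paragraph{Combining the ingredients.}

\begin{proof}[Proof of Lemma~\ref{lem.merge}]
Write $u=(u_{j,i})_{i\in[n]}$ and $E=E_1+E_2$. Round $j$ applies $\Sc_{s_ju}$, $\Sh$, $\Sc_{\gamma_{j+1}u}$ and $\Sh$, in this order. The set $E$ is closed and has at most $r^2$ elements. By Proposition~\ref{prop.closed}, these have degree at most $D$, so $\ip ue\le pD=A$ for all $e\in E$.

For part~1, Proposition~\ref{prop.basic} shows that $W_1^+$ is $(\gamma_j-s_jA-\gamma_{j+1}A)$-close to $E_1$. This quantity is at least $\gamma_{j+1}$ by~\eqref{eq.budget}.

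For part~2, consider distinct $e,e'\in E$. Then
\[
 \ip ue-\ip u{e'}\equiv\sum_i(e_i-e'_i)\,a_j^{h_{z_j}(i)}\pmod p .
\]
The hash function is injective on the variables that occur, and $|e_i-e_i'|\le D<p$. So the right-hand side is a nonzero polynomial in $a_j$ over $\Z_p$, of degree less than $m$. A union bound over the fewer than $r^4/2$ pairs shows that $u$ fails to separate $E$ with probability at most $r^4m/(2p)\le1/4$.

Fix $a_j$ such that $u$ separates $E$. By Proposition~\ref{prop.basic}, $W$ is $\gamma_j$-close to $E$. Lemma~\ref{lem.isolate} provides a set of at most $rA$ real numbers that does not depend on $\sigma_j$. The $4rA$ possible values of $s_j$ are $2\mu_j$ apart, so each of those numbers is at distance less than $\mu_j$ from at most one of them. By~\eqref{eq.budget}, with probability at least $3/4$ over $\sigma_j$ the space $\Sc_{s_ju}W$ is $\mu_j$-close to a set $S\subseteq E$ of size $\dim W$.

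In that case, after the first shift the space is $\mu_j$-close to $U=\Sh\F[S]$. By Lemma~\ref{lem.lead} and~\eqref{eq.budget}, after the second scaling it is $\gamma_{j+1}$-close to $\In_u(U)$. By Lemma~\ref{lem.closure}, this is a closed subset of $E$ of size $\dim W$. The second shift therefore preserves the closeness.
\end{proof}

\section{Concentration}\label{s.walk}

In this section we prove Theorem~\ref{thm.conc}. Fix $V$ and its hierarchy, and choose the seed uniformly at random. We extend the walk by one more step $z_L$, which serves only the analysis.

For a node $I$, let $W_I^{(j)}$ be the image of the $\K$-span of $V_I(V)$ under the substitution~\eqref{eq.init} and rounds $0,\dots,j-1$. These substitutions are invertible over $\K$ and act on each variable separately. So $1\le\dim W_I^{(j)}=\dim V_I(V)\le r$. If $I$ has children $I_1$ and $I_2$, then $W_I^{(j)}\subseteq W_{I_1}^{(j)}\cdot W_{I_2}^{(j)}$ by Proposition~\ref{prop.tensor}.

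\paragraph{Settling the nodes.}
At each time $j$ some nodes are \emph{settled}, and all descendants of a settled node are settled. The maximal settled nodes form the \emph{frontier}. We maintain the following invariant:
\begin{equation}\label{eq.inv}
 \text{for each frontier node $I$, the space $W_I^{(j)}$ is $\gamma_j$-close to a closed set $E_I$ of size $\dim V_I(V)$.}
\end{equation}

At time $0$ exactly the leaves are settled. To check~\eqref{eq.inv} for a leaf $I=\{i\}$, use the closed set $\{0,\dots,d\}$ of exponents of $y_i$ and the weight $1$. By Lemma~\ref{lem.lead}, the first scaling in~\eqref{eq.init} makes the space $(d+1)\gamma_0$-close to a set $S$ of size $\dim V_I(V)$. After the shift it is equally close to $\Sh\F[S]$. By Lemmas~\ref{lem.lead} and~\ref{lem.closure}, the second scaling makes it $\gamma_0$-close to a closed set of size $|S|$. The last shift preserves this.

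An unsettled node is \emph{ready} if both of its children are settled. In round $j$, a ready node $I$ with children $I_1$ and $I_2$ becomes settled if $W_I^{(j+1)}$ is $\gamma_{j+1}$-close to a closed subset of $E_{I_1}+E_{I_2}$ of size $\dim V_I(V)$. We then let $E_I$ be the first such subset in some fixed order. No other node becomes settled. The nodes that stay on the frontier keep their sets, which maintains~\eqref{eq.inv} by part~1 of the Merge Lemma. The state at time $j$ depends only on the rounds before $j$.

For an unsettled node $I$, let $k(I)$ be the number of edges on a longest downward path from $I$ through unsettled nodes. Thus $k(I)=0$ exactly when $I$ is ready. Let $X(I)$ be the set of variables that occur in $E_J$ for some frontier node $J$ below $I$. We use three facts.
\begin{itemize}
\item[(a)] We have $|X(I)|\le2^{k(I)+1}r$, by Proposition~\ref{prop.closed}.
\item[(b)] If $I$ remains unsettled through a round, then $X(I)$ does not grow and $k(I)$ drops by at most $1$.
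\item[(c)] Condition on $z_0,\dots,z_j$ and on the rounds before $j$. If $I$ is ready and $h_{z_j}$ is injective on $X(I)$, then $I$ becomes settled in round $j$ with probability at least $1/2$. This is part~2 of the Merge Lemma.
\end{itemize}

\paragraph{Anticipating collisions.}
We cannot apply~\eqref{eq.collide} to the set $X(I)$ in~(c), because $X(I)$ is correlated with $z_j$. Instead, for each pair of variables we track how much the present position of the walk raises the chance of a collision $k$ steps ahead. Let $\delta_k=16^{-k}/(256\,r^2)$. Let $\|\cdot\|$ be the $\ell_2$-norm with respect to the uniform distribution on $\Z_q^2$.

\begin{lemma}\label{lem.phi}
For every pair $P=\{i,i'\}\subseteq[n]$ there are nonnegative functions $\varphi_{P,0},\varphi_{P,1},\dots$ on $\Z_q^2$ such that $\varphi_{P,0}(z)$ is the indicator of $h_z(i)=h_z(i')$ and, for all $k\ge0$,
\[
 M\varphi_{P,k}\le\varphi_{P,k+1}+\delta_k\quad\text{pointwise},\qquad\qquad\|\varphi_{P,k}\|\le\delta_k .
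\]
\end{lemma}
\begin{proof}
Put $\varphi_{P,k+1}=\max(0,\,M\varphi_{P,k}-\delta_k)$, so that the first inequality holds. The second holds for $k=0$ by~\eqref{eq.collide}. If it holds for $k$, then the mean $\theta$ of $\varphi_{P,k}$ is at most $\delta_k$. Hence $0\le\varphi_{P,k+1}\le|M(\varphi_{P,k}-\theta)|$ pointwise, and $\|\varphi_{P,k+1}\|\le\|\varphi_{P,k}-\theta\|/16\le\delta_{k+1}$.
\end{proof}

By~(a), the set $X(I)$ contains at most $2\cdot4^{k(I)}r^2$ pairs. The mixing of the walk outweighs this number:
\begin{equation}\label{eq.tail}
 \sum_{P\subseteq X(I)}\ \sum_{k\ge\max(k(I)-1,0)}2^k\delta_k
 \ \le\ 2\cdot4^{k(I)}r^2\cdot\frac1{256\,r^2}\cdot\frac87\cdot8^{1-k(I)}\ \le\ \frac1{12}.
\end{equation}

\paragraph{Potential function.}
Give each node the weight $\rho(I)=3^{\operatorname{depth}(I)}$. With $I$ ranging over the nodes that are unsettled at time $j$, define
\[
 \Phi_j=\sum_I\rho(I),\qquad\qquad
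 \Psi_j=\sum_I\rho(I)\sum_{P\subseteq X(I)}\ \sum_{k\ge k(I)}2^k\varphi_{P,k}(z_j).
\]
The series converge, since $\varphi_{P,k}\le q\,\delta_k$ pointwise.

\begin{lemma}\label{lem.potential}
For $0\le j<L$, conditioned on $z_0,\dots,z_j$ and on the rounds before $j$,
\[
 \Ex[\Phi_{j+1}+\Psi_{j+1}]\le\tfrac34(\Phi_j+\Psi_j).
\]
\end{lemma}
\begin{proof}
In this proof, $k(I)$, $X(I)$ and readiness refer to time $j$. Let $\Phi^*$ be the total weight of the ready nodes. Let $\Psi^*$ be the sum of the terms of $\Psi_j$ with $k=0$, that is,
\[
 \Psi^*=\sum_{I\text{ ready}}\rho(I)\sum_{P\subseteq X(I)}\varphi_{P,0}(z_j).
\]

Every unsettled node is ready or is an ancestor of a ready node. A node $I$ and its ancestors have total weight at most $\frac32\rho(I)$. So $\Phi^*\ge\frac23\Phi_j$. The ready nodes $I$ for which $h_{z_j}$ is not injective on $X(I)$ have total weight at most $\Psi^*$. By~(c),
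\begin{equation}\label{eq.Phi}
 \Ex[\Phi_{j+1}]\le\Phi_j-\tfrac12(\Phi^*-\Psi^*)\le\tfrac23\Phi_j+\tfrac12\Psi^* .
\end{equation}

By~(b) and nonnegativity, whatever happens in round $j$,
\[
 \Psi_{j+1}\le\sum_I\rho(I)\sum_{P\subseteq X(I)}\ \sum_{k\ge\max(k(I)-1,0)}2^k\varphi_{P,k}(z_{j+1}),
\]
where $I$ ranges over the nodes that are unsettled at time $j$. The only random quantity on the right is $z_{j+1}$, a uniform neighbor of $z_j$. By Lemma~\ref{lem.phi}, the expectation of $2^k\varphi_{P,k}(z_{j+1})$ is at most
\[
 \tfrac12\cdot2^{k+1}\varphi_{P,k+1}(z_j)+2^k\delta_k .
\]
The index $k+1$ runs over the integers that are at least $\max(k(I),1)$, so the first summands add up to $\frac12(\Psi_j-\Psi^*)$. By~\eqref{eq.tail}, the second summands add up to at most $\frac1{12}\Phi_j$. Thus
\begin{equation}\label{eq.Psi}
 \Ex[\Psi_{j+1}]\le\tfrac12(\Psi_j-\Psi^*)+\tfrac1{12}\Phi_j .
\end{equation}
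The sum of the bounds in~\eqref{eq.Phi} and~\eqref{eq.Psi} is $\frac34\Phi_j+\frac12\Psi_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.conc}]
The hierarchy has fewer than $2^\Delta$ internal nodes, so $\Phi_0\le6^\Delta$. The state at time $0$ does not depend on the seed, and $z_0$ is uniform. By Lemma~\ref{lem.phi} and~\eqref{eq.tail}, $\Ex[\Psi_0]\le\Phi_0/12$. If the root is unsettled at time $L$, then $\Phi_L\ge1$. By Lemma~\ref{lem.potential} and Markov's inequality, this has probability at most
\[
 (3/4)^L\cdot2\cdot6^\Delta\le2^{-\ell},
\]
where we use $(3/4)^7<1/6$ and $(3/4)^3<1/2$.

Suppose that the root is settled at time $L$. Its space consists of the polynomials $f\bigl((G_i(t)+t^{b_i}y_i)_i\bigr)$ for $f$ in the $\K$-span of $V$. By~\eqref{eq.inv}, this space is $1$-close to a closed set $E$ of size $\dim V$. So each of its nonzero elements contains a monomial from $E$. Dropping the factors $t^{b_i}$ does not change which monomials appear.
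\end{proof}

\section{Sums}\label{s.sums}

We now prove Theorem~\ref{thm.sums}. Following~\cite{GKST17}, we eliminate one summand at a time with a linear functional on a block of variables. Concentration lets us express that functional through Taylor coefficients of small support. The \emph{support} of a monomial is the number of variables it involves.

We may assume $c\le n$, since otherwise a full grid of $(d+1)^n$ points meets the bound. Let $r_1=\max(w^3,c)$ and $r_{k+1}=r_k(r_k+2)$, so that $r_{k+1}+1=(r_1+1)^{2^k}$. By Proposition~\ref{prop.hier}, each summand has rank at most $r_1$ on some hierarchy of depth at most $\Delta=O(\log n)$. Use the generator with $r=r_{c+1}$ and $L=7\Delta+3\ell+3$, where $\ell=\lceil\log_2(2c)\rceil$.

\begin{lemma}\label{lem.sums}
Let $1\le k\le c$. Let $f\ne0$ be a sum of at most $c-k+1$ polynomials in a common nonempty set of variables. Suppose that each has individual degree at most $d$ and rank at most $r_k$ on its own hierarchy of depth at most $\Delta$. Then for all but a $(c-k+1)2^{-\ell}$ fraction of the seeds, $f(G(t)+y)$ contains a monomial of support at most $\sum_{i=k}^c\log_2r_{i+1}$.
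\end{lemma}
\begin{proof}
We use downward induction on $k$. Write $f=f_1+f_2+\cdots$. If $f$ has rank at most $r_k$ on the hierarchy of $f_1$, then Theorem~\ref{thm.conc} shows that the constant term of $f(G(t)+y)$ is nonzero for all but a $2^{-\ell}$ fraction of the seeds. This covers the case of a single summand, and in particular $k=c$.

Otherwise, let $J$ be a minimal node of that hierarchy with $\dim V_J(f)>r_k$. It is not the root, where the dimension is $1$. If $J$ is internal, then $\dim V_J(f)\le r_k^2$ by Proposition~\ref{prop.tensor}. If $J$ is a leaf, then it is a leaf of every hierarchy, and $\dim V_J(f)\le cr_k\le r_k^2$. In both cases the space $V_J(f)$ has rank at most $r_{k+1}$ on the hierarchy below $J$.

As $\dim V_J(f_1)\le r_k$, there is some $g\in V_J(f)\setminus V_J(f_1)$. The space $V_J(f_1)+\spn(g)$ has dimension at most $r_k+1$, so its dual is spanned by at most $r_k+1$ functionals that each extract the coefficient of one monomial. Let $\lambda$ be a combination of these that vanishes on $V_J(f_1)$ but not on $g$. Applying $\lambda$ to the variables $x_J$ gives a nonzero polynomial
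\[
 \lambda f=\lambda f_2+\lambda f_3+\cdots
\]
in the remaining variables. It does not depend on the seed.

Delete the variables of $J$ from the hierarchy of $f_i$. For a node $I$ and a monomial $x_J^e$, consider the coefficient of $x_J^e$ in $f_i$. Its coefficient space at $I\setminus J$ is contained in a linear image of $V_I(f_i)$, so it has dimension at most $r_k$. Hence $\lambda f_i$ has rank at most $(r_k+1)r_k\le r_{k+1}$ on the resulting hierarchy, and the induction hypothesis applies to $\lambda f$.

For all but a $(c-k+1)2^{-\ell}$ fraction of the seeds, the following two statements therefore both hold.
\begin{itemize}
\item The polynomial $(\lambda f)(G(t)+y)$ contains a monomial $y^{e'}$ of support at most $\sum_{i=k+1}^c\log_2r_{i+1}$.
\item The conclusion of Theorem~\ref{thm.conc} holds for $V_J(f)$, with a closed set $E$ of size at most $r_{k+1}$.
\end{itemize}
For $e\in E$, let $\tau_e$ be the functional that maps a polynomial $g'$ in the variables $x_J$ to the coefficient of $y^e$ in $g'(G(t)+y)$. By the second statement, these functionals span the dual of the $\K$-span of $V_J(f)$. So on that space $\lambda=\sum_{e\in E}\kappa_e\tau_e$ for some $\kappa_e\in\K$. It follows that
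\[
 [y^{e'}]\,(\lambda f)(G(t)+y)=\sum_{e\in E}\kappa_e\cdot[y^{e+e'}]\,f(G(t)+y),
\]
where brackets denote coefficients. The left-hand side is nonzero, so $f(G(t)+y)$ contains some $y^{e+e'}$ with $e\in E$. By Proposition~\ref{prop.closed}, $y^e$ has support at most $\log_2r_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.sums}]
Let $f$ be a nonzero sum. By Lemma~\ref{lem.sums} with $k=1$, for at least half of the seeds $f(G(t)+y)$ contains a monomial of support at most
\[
 \kappa=\bigl\lceil2^{c+1}\log_2(r_1+1)\bigr\rceil=O(2^c\log(cw)).
\]
Setting the variables $y_i$ outside that monomial to zero leaves a nonzero polynomial of individual degree at most $d$. Fix a set $Y\subseteq\F$ of $d+1$ elements that contains $0$. Then $f(G(t)+v)\ne0$ for some $v\in Y^n$ with at most $\kappa$ nonzero entries, and there are $(nd)^{O(\kappa)}$ such vectors.

The hitting set consists of the points $G(\tau)+v$, for all seeds, all such $v$, and $nd(d+4)\gamma_0+1$ values $\tau\in\F$. Since $L=O(\log n)$ and $\log D=O(\kappa)$, its size is $(nd)^{O(\kappa)}$ by~\eqref{eq.size}.
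\end{proof}

\end{document}
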